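\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\hex}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Crystallization of the planar Coulomb gas]{Crystallization of the planar Coulomb gas at low temperatures, at every point and scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar Coulomb gas crystallizes in the freezing regime $\beta_n\gtrsim\log n$. Almost surely for large $n$, the total squared deviation of the particles from a triangular arrangement is $O(L+L^2/\beta_n)$ in every disk of radius $L/\sqrt n$. The disk may be microscopic or macroscopic, and may lie in the bulk or at the edge of the droplet. Both terms are necessary. In particular, the number of defects in a microscopic window is at most of the order of its perimeter, wherever the window is placed. For Fekete configurations, all but $O(\sqrt n)$ Voronoi cells are nearly regular hexagons, and the orientation of the crystal is coherent over macroscopic distances.

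The proof starts from the recently constructed sharp Gaussian minorants of the triangular lattice. We derive from them a local stability estimate, and match it with an explicit crystal of variable density.
\end{abstract}

\maketitle

\section{Introduction}

The planar Coulomb gas with external potential $Q:\C\to\R\cup\{+\infty\}$ and inverse temperature $\beta$ is the random configuration $\{z_j\}_{j=1}^n$ with density proportional to $e^{-\beta H_n}$, where
\[
H_n=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+n\sum_{j=1}^nQ(z_j).
\]
For $\beta=\infty$ we take any minimizer of $H_n$, that is, a \emph{Fekete configuration}. The particles gather on the \emph{droplet} $S$, the support of the equilibrium measure \cite{SaTo}. On $S$ this measure has density $\Delta Q/4\pi$, where $\Delta$ is the usual Laplacian. We work under the hypotheses of \cite{MR}:
\begin{enumerate}[label=(\alph*)]
\item $Q$ is lower semicontinuous and finite on a set of positive capacity, and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$;
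\item near $S$, the potential is real-analytic and $\Delta Q>0$;
\item $S$ is connected, has smooth boundary, and equals the coincidence set of the obstacle problem for $Q$.
\end{enumerate}
Our subject is the \emph{freezing regime}
\begin{equation}\label{eq:regime}
c\log n\le\beta_n\le\infty,
\end{equation}
with $c>0$ fixed. Configurations with different $n$ are drawn independently.

Under \eqref{eq:regime}, the gas is almost surely separated and equidistributed at the scale $n^{-1/2}$ \cite{Am18,AR}. Marceca and Romero \cite{MR} showed that the discrepancy in a microscopic window is bounded by its perimeter, up to logarithms, uniformly in the position of the window. In these respects the gas behaves as a lattice would. The conjecture in the background, which goes back to Abrikosov, is that it \emph{is} a triangular lattice apart from defects. Counting particles cannot decide this, as it does not tell one lattice from another or from a glass. We prove such a statement, with the same uniformity as in \cite{MR} and with an optimal bound on the defects.

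\subsection{Crystallization}
For $z_j\in S$, the triangular lattice of density $n\Delta Q(z_j)/4\pi$ has spacing
\[
a_j=\Big(\frac{8\pi}{\sqrt3\,n\Delta Q(z_j)}\Big)^{1/2}.
\]
Suppose that $B(z_j,3a_j/2)$ contains exactly six other particles $z_{j_1},\dots,z_{j_6}$. We define the \emph{distortion} at $z_j$ by
\[
\eps_j=\min\Big\{1,\ \min\max_{1\le k\le6}\Big|\frac{z_{j_k}-z_j}{a_j}-e^{i(\theta+k\pi/3)}\Big|\Big\},
\]
where the inner minimum is over $\theta\in\R$ and over the labellings of the six particles. In all other cases, including $z_j\notin S$, we set $\eps_j=1$. For $\Omega\subseteq\C$ let
\[
\DD_n(\Omega)=\sum_{z_j\in\Omega}\eps_j^2 .
\]
At most $\delta^{-2}\DD_n(\Omega)$ particles in $\Omega$ have distortion $\ge\delta$. In particular, the number of non-hexagonal Voronoi cells with center in $\Omega$ is $O(\DD_n(\Omega))$.

\begin{theorem}\label{thm:main}
Assume (a)--(c) and \eqref{eq:regime}. There is a deterministic constant $C=C(c,Q)$ such that, almost surely, for all sufficiently large $n$,
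\begin{equation}\label{eq:main}
\DD_n\big(B(p,L/\sqrt n)\big)\le C\Big(L+\frac{L^2}{\beta_n}\Big)\qquad\text{for all }p\in\C\text{ and }L\ge1 .
\end{equation}
\end{theorem}

Two special cases deserve mention. A compact window $\Omega$ with connected boundary has diameter at most $\mathcal H^1(\partial\Omega)$. Hence, if $|\Omega|\ge1$, then almost surely
\[
\limsup_{n\to\infty}\ \sup_{p\in\C}\ \DD_n(p+\Omega/\sqrt n)\le C\,\mathcal H^1(\partial\Omega).
\]
So \emph{every} microscopic limit of the gas, along any sequence of zooming points, is a triangular crystal with at most $O(L)$ defects in each disk of radius $L$. At the other extreme, $L\asymp\sqrt n$ shows that a Fekete configuration has $O(\sqrt n)$ defects in all.

Neither term in \eqref{eq:main} can be improved, and the first one is not just an edge effect.

\begin{theorem}\label{thm:sharp}
Under the same assumptions there are $c',L_0>0$ such that the following hold.
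\begin{enumerate}[label=(\roman*)]
\item Almost surely, for large $n$, we have $\DD_n(B(p,L/\sqrt n))\ge c'L$ for all $p\in\partial S$ and $L_0\le L\le\sqrt n$.
\item If $B\subseteq S$ is an open disk in which $\log\Delta Q$ is not harmonic, then almost surely $\liminf_n\DD_n(B)/\sqrt n>0$.
\item $\mathbf E\,\DD_n(\C)\ge c'n/\beta_n$ for large $n$.
\end{enumerate}
\end{theorem}

\subsection{Orientational order and disks}
Small distortions could add up and make the crystal turn. The bound \eqref{eq:main} is strong enough to control this. For $z\in\C$, let $z_j$ be the particle nearest to $z$ and $z_k$ the particle nearest to $z_j$, with ties broken by the labels. The \emph{bond orientation} at $z$ is
\[
\Psi_n(z)=\Big(\frac{z_k-z_j}{|z_k-z_j|}\Big)^6 .
\]

\begin{theorem}\label{thm:orient}
Under the same assumptions, the following holds almost surely for large $n$. If $1\le L\le\beta_n$, $B(p,4L/\sqrt n)\subseteq S$ and $0<|h|\le L/2$, then the mean of $|\Psi_n(z+h/\sqrt n)-\Psi_n(z)|$ over $z\in B(p,L/\sqrt n)$ is at most
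\[
C\Big(\frac{|h|}L\log\frac L{|h|}+\frac1{\sqrt L}\Big).
\]
\end{theorem}

Thus, on average, the orientation persists over about $\min\{\beta_n,\sqrt n\}$ lattice spacings. When $\beta_n\ge\sqrt n$, the sequence $\Psi_n$ is relatively compact in $L^1(S)$, so its limits have modulus one. In this sense Fekete configurations have long-range orientational order.

It is suggested in \cite{MR} that disks may have discrepancy below the perimeter, as they do for lattices. This is so at all but a vanishing fraction of the centers.

\begin{coro}\label{cor:gauss}
Under the same assumptions, fix $L\ge1$. Almost surely, for large $n$,
\[
\Big|\#\{j:z_j\in B(p,L/\sqrt n)\}-\tfrac14\Delta Q(p)L^2\Big|\le CL^{2/3}
\]
for all $p\in S$ outside a set of area at most $C_L(n^{-1/2}+\beta_n^{-1})$. The constant $C$ does not depend on $L$.
\end{coro}

\subsection{Earlier work}
Sandier and Serfaty \cite{SS} showed that Fekete configurations minimize, on average, a renormalized energy, and conjectured that the triangular lattice attains its minimum. The equidistribution of this energy in the bulk, and local laws at positive temperature, are due to Rota Nodari and Serfaty \cite{RNS} and to Armstrong and Serfaty \cite{AS}. These results do not identify the minimizers.

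In September 2026, OpenAI \cite{OA1,OA2} gave a computer-assisted proof of the universal optimality of the triangular lattice, conjectured by Cohn and Kumar \cite{CK}. By \cite{PS}, this gives the minimal value of the renormalized energy. Questions of uniqueness were then taken up by Faulhuber and Petersen \cite{FP}. Muratov and Simon \cite{MS} have announced rigidity estimates on flat tori, which bound the number of bad Voronoi cells by the total excess energy. A global defect bound on the sphere appears in \cite[Appendix B]{LLL}. Theorem~\ref{thm:main} differs from these results in being local and of optimal order, and in allowing positive temperature, a variable density and a free boundary.

From this recent work we use a single statement, Theorem~\ref{thm:OA} below. It comes from a preprint, whose authors report a Lean formalization of it. All our results except Theorem~\ref{thm:sharp} depend on it.

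\subsection{Technical overview and methods}
We compare the electric energy in a region of size $L$ with that of the perfect lattice, with an error $O(L)$ in both directions.

For the lower bound we write the logarithm as a mixture of Gaussians, as in \cite{PS}, and apply the linear programming bound of \cite{CK} to each Gaussian. A sliding localization in the spirit of \cite{CLY}, at scale $\sqrt L$, accounts for the variable density. To control $\DD_n$ we need the minorants to touch the Gaussian in a nondegenerate way. In \cite{FP}, quantitative information is extracted from the particular construction of the minorants. We show that the nondegeneracy needed here is automatic for steep Gaussians (Lemma~\ref{lem:cert}).

For the upper bound we must build a crystal with prescribed density $\rho$. When $\log\rho$ is not harmonic, the metric $\rho|dz|^2$ is curved and dislocations appear, as physicists have long known \cite{BNT}. Spreading them evenly would cost $L\log L$. We place them on a hierarchy of small-angle grain boundaries \cite{RS}, arranged like a branched transport network \cite{Xia}, at total cost $O(L)$. The density is then corrected by a flow of the type used in \cite{Mo,KM}.

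The crystal is inserted into the gas by a simple form of the screening procedure of \cite{SS,AS}. This is possible up to the edge because the estimates quoted from \cite{MR} give a pointwise bound on the electric field. A volume estimate then handles the entropy.

Finally, the conjugate of $\Psi_n$, multiplied by $(\Delta Q)^3$, is holomorphic up to errors controlled by $\DD_n$. This gives both Theorem~\ref{thm:orient} and Theorem~\ref{thm:sharp}(ii). It plays the role of the rigidity estimates of \cite{FJM,MSZ}, and has the advantage that no angle has to be lifted.

\subsection{Further remarks}
The term $L^2/\beta_n$ reflects thermal vibrations. Topological defects of thermal origin should be much rarer, but we do not prove this, nor do we prove long-range order at fixed $\beta$. We also leave open whether the discrepancy of disks is $o(L)$ at \emph{every} bulk point.

\subsection*{Organization}
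Section~\ref{sec:pre} sets up the electric formulation and the a priori bounds. Sections~\ref{sec:low} and~\ref{sec:up} contain the lower and upper energy estimates. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the other results in Section~\ref{sec:or}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and basic facts}
The symbols $\lesssim$, $O(\cdot)$, $C$ and $c_1$ refer to positive constants that depend only on $Q$, $c$ and the number of derivatives involved. They may change from line to line.

From now on we use the microscopic variable $x=\sqrt n\,z$. We write $X=\{x_j\}$ for the configuration, $\delta_X=\sum_j\delta_{x_j}$ and $S_n=\sqrt n\,S$. We write $\DD$ and $\Psi$ for $\DD_n$ and $\Psi_n$ in this variable. Fix a smooth positive function $\rho_0$ that equals $\Delta Q/4\pi$ near $S$ and is constant near infinity. Set $\rho(x)=\rho_0(x/\sqrt n)$ and $m=\rho\one_{S_n}$. For $1\le L\lesssim\sqrt n$,
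\begin{equation}\label{eq:rho}
\rho\asymp1,\qquad|\nabla^j\rho|\lesssim L^{-j}.
\end{equation}

Let $\Lambda=a(\Z+e^{i\pi/3}\Z)$, with $a^2=2/\sqrt3$, be the triangular lattice of density one. Its dual is $i\Lambda$, and its Voronoi cell is a regular hexagon $\hex$. We fix a small $\delta_0>0$ and call $x_j$ \emph{good} if $\eps_j<\delta_0$. The Delaunay triangles at a good particle are the six triangles it forms with consecutive neighbors, because their circumdisks lie well inside the disk used to define $\eps_j$.

Since $\partial S$ is smooth, $S$ is a finite union of bi-Lipschitz images of the unit square. The images of its dyadic subsquares, dilated by $\sqrt n$, will be called \emph{boxes}. Thus a box of size $L$ is a set $\Omega=\Gamma([0,L]^2)\subseteq S_n$, where $\Gamma$ has bounded bi-Lipschitz constant. There are $O(n)$ boxes of size at least $1$. For $1\le L\le\sqrt n$, each set $B(p,L)\cap S_n$ is covered by $O(1)$ boxes of size $\asymp L$. The unit neighborhood of $\partial\Omega$ has area $O(L)$. All our estimates on boxes are trivial for bounded $L$, so we assume that $L$ is large.

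\begin{lemma}\label{lem:div}
Let $k$ have integral zero and support in a square of side $t$, and suppose that $|\nabla^jk|\le At^{-j}$ for $0\le j\le J$. Then $k=\dv V$, with $V$ supported in the same square and $|\nabla^jV|\lesssim At^{1-j}$ for $0\le j\le J$.
\end{lemma}
\begin{proof}
Let $\bar k(x_2)=\int k\,dx_1$, and let $\phi(x_1)$ be a bump of integral one adapted to the square. Take $V_1=\int_{-\infty}^{x_1}(k-\phi\bar k)$ and $V_2=\phi\int_{-\infty}^{x_2}\bar k$.
\end{proof}

\subsection{Electric fields}
For a signed measure $\sigma$, let $U^\sigma=-\log|\cdot|*\sigma$ and $I(\sigma)=\int U^\sigma d\sigma$. Let $F(\sigma)$ be the same double integral with the diagonal removed. For a suitable constant, the function $\zeta=2U^m+nQ(\cdot/\sqrt n)-\mathrm{const}$ is nonnegative and vanishes on $S_n$ \cite{SaTo}. Expanding $F$ gives
\begin{equation}\label{eq:split}
H_n=F(\delta_X-m)+\sum_j\zeta(x_j)+\mathrm{const}.
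\end{equation}

We smear the particles with a smooth radial probability density $b$ supported in $B(0,r)$. The small radius $r=r(c,Q)$ is restricted in Lemma~\ref{lem:field} and Propositions~\ref{prop:up} and~\ref{prop:glue}. Put $k_b=U^{\delta_0}-U^b$, where $\delta_0$ here denotes the unit mass at the origin. This function is supported in $B(0,r)$, and
\[
2\int k_b=\gamma:=\pi\int|x|^2b(x)\,dx .
\]
Let $Y$ be finite and $2r$-separated, and let $m'$ be a bounded, compactly supported function of integral $\#Y$. By Newton's theorem,
\begin{equation}\label{eq:smear}
F(\delta_Y-m')=I(b*\delta_Y-m')-\#Y\,I(b)-2\sum_{y\in Y}(k_b*m')(y).
\end{equation}
If $\sigma$ is a bounded, compactly supported density of integral zero, then
\begin{equation}\label{eq:thomson}
I(\sigma)=\min\Big\{2\pi\int|E|^2:\ \dv E=\sigma\Big\},
\end{equation}
and the minimum is attained at $E=-\nabla U^\sigma/2\pi$. Finally, suppose that $Y$ is $2r$-separated and that $\dv E=b*\delta_Y-\rho$ in a box $\Omega$, with $|E|\lesssim1$. Integration by parts gives
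\begin{equation}\label{eq:lin}
\sum_{y\in Y\cap\Omega}G(y)=\int_\Omega G\rho+O\big(L\|G\|_\infty+L^2\|\nabla G\|_\infty\big).
\end{equation}

We next record the energy of the lattice. Let
\[
g_\alpha(x)=e^{-\pi\alpha|x|^2},\qquad\Theta(\alpha)=\sum_{\lambda\in\Lambda}g_\alpha(\lambda),\qquad\vartheta(\alpha)=\Theta(\alpha)-\frac1\alpha .
\]
We have $\vartheta(\alpha)=(\Theta(1/\alpha)-1)/\alpha$ by Poisson summation, so $\vartheta$ is exponentially small as $\alpha\to0$. Frullani's formula reads
\begin{equation}\label{eq:frullani}
-\log|x|=\frac12\int_0^\infty\big(g_\alpha(x)-e^{-\pi\alpha}\big)\frac{d\alpha}\alpha .
\end{equation}
It shows that, for a constant $c_\Lambda$ and all $t>0$,
\begin{equation}\label{eq:cL}
\frac12\int_0^\infty\big(\vartheta(\alpha/t)-1+e^{-\pi\alpha}\big)\frac{d\alpha}\alpha=c_\Lambda-\frac12\log t .
\end{equation}
The periodic Green function of $\Lambda$ is $G_\Lambda(x)=\frac12\int_0^\infty(\sum_\lambda g_\alpha(x-\lambda)-\frac1\alpha)\frac{d\alpha}\alpha$. The function $G_\Lambda(x)+\log|x|-\pi|x|^2/2$ is harmonic near $0$, where it takes the value $c_\Lambda$. Integrate $G_\Lambda(\sqrt t(x-y))$ against $b(x)b(y)$. We find that the periodic gradient field of the smeared lattice of density $t\asymp1$ has energy $2\pi\int|E|^2=e(t)/t$ per cell, where
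\begin{equation}\label{eq:e}
e(t)=t\big(c_\Lambda-\tfrac12\log t+I(b)+\gamma t\big).
\end{equation}

\subsection{A priori bounds}
The weighted Lagrange polynomials of the configuration are
\[
\ell_j(z)=e^{-n(Q(z)-Q(z_j))/2}\prod_{k\ne j}\frac{z-z_k}{z_j-z_k}.
\]
We say that $X\in\GG_n$ if the following hold:
\begin{itemize}
\item $X$ is $r_0$-separated, and $\max_j\|\ell_j\|_\infty\le M$;
\item every particle is within distance $M$ of $S_n$;
\item every point of $S_n$ is within distance $M$ of a particle.
\end{itemize}
There are $r_0,M>0$, depending only on $c$ and $Q$, such that
\begin{equation}\label{eq:apriori}
\text{almost surely, }X\in\GG_n\text{ for all large }n .
\end{equation}
The first two properties are \cite[Lemmas 5.4 and 4.1(i)]{MR}, which come from \cite{Am21,AR}. The third follows from \cite[Theorem 1.1]{MR}, applied to a large disk. As noted there, these results include $\beta=\infty$; see also \cite{AOC}.

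\begin{lemma}\label{lem:field}
Let $2r\le r_0$ and $X\in\GG_n$, with $n$ large. Then the field $E=-\nabla U^{b*\delta_X-m}/2\pi$ satisfies $|E|\lesssim1$ on $\C$.
\end{lemma}
\begin{proof}
By Harnack's inequality, a function that is bounded above, has bounded Laplacian and vanishes at some point of a given disk has bounded gradient on that disk, provided the first two bounds hold on a disk twice as large. We apply this on $B(x_j,M+1)$ to $-\zeta$ and to
\[
v=\log|\ell_j|+\sum_{k\ne j}k_b(\cdot-x_k).
\]
Here $\ell_j$ is written in the microscopic variable. The function $v$ has bounded Laplacian and $v(x_j)=0$. It is bounded above because $v=b*\log|\ell_j|+O(1)$. Since
\[
U^{b*\delta_X-m}=U^b(\cdot-x_j)-v-\zeta/2+\mathrm{const},
\]
the field is bounded on $B(x_j,M+1)$. These disks cover a neighborhood of the support of $b*\delta_X-m$. Outside that support, the components of $E$ are harmonic and vanish at infinity, so the maximum principle applies.
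\end{proof}

\section{Stability of the triangular lattice}\label{sec:low}

\subsection{Sharp minorants}
We use the convention $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. The next result is \cite[Theorem 1.2]{OA1}; see \cite{OA2} for another construction.

\begin{theorem}[OpenAI]\label{thm:OA}
For each $\alpha>0$ there is a real radial Schwartz function $f_\alpha$ on $\R^2$ such that $f_\alpha\le g_\alpha$ and $\widehat f_\alpha\ge0$ everywhere, $f_\alpha=g_\alpha$ on $\Lambda\setminus\{0\}$, and $\widehat f_\alpha=0$ on $i\Lambda\setminus\{0\}$.
\end{theorem}

Set $\vartheta_1=\alpha\vartheta'$, $\vartheta_0=\vartheta+\vartheta_1$ and $\varpi(\alpha)=\min\{\alpha,1/\alpha\}$. The functions $\vartheta'$ and $\vartheta_1$ are $O(\varpi)$. So are $(\alpha\partial_\alpha)^j\vartheta_0$ and $(\alpha\partial_\alpha)^j\vartheta_1$ for $j=1,2$.

\begin{lemma}\label{lem:cert}
Let $f=f_\alpha$ be any function as in Theorem~\ref{thm:OA}, and let $h=g_\alpha-f\ge0$.
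\begin{enumerate}[label=(\roman*)]
\item $h(0)=\vartheta_0(\alpha)$, $\int h=\vartheta_1(\alpha)$ and $\int|x|^2h\le\vartheta'(\alpha)/\pi$.
\item There is $\alpha_1$ with the following property. For each compact $J\subset[\alpha_1,\infty)$ there is $\eta>0$ such that, for $\alpha\in J$,
\[
h(x)\ge\eta(|x|-a)^2\quad\text{if }|x|\le a+\eta,\qquad\widehat f(\xi)\ge\eta\quad\text{if }|\xi|\le\eta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The function $h$ has a minimum at each nonzero point of $\Lambda$, and $\widehat f$ has one at each nonzero point of $i\Lambda$. At these points the gradients vanish and the Laplacians are nonnegative. Apply Poisson summation to $f(t\,\cdot)$, and differentiate at $t=1$. We get
\[
f(0)+\Theta-1=\widehat f(0),\qquad\widehat f(0)=-\alpha\Theta'(\alpha)>0 ,
\]
which gives the two identities in (i). Poisson summation for $|x|^2f$ gives
\[
-\frac{\Theta'(\alpha)}\pi=\sum_\Lambda|\lambda|^2f(\lambda)=-\frac1{4\pi^2}\sum_{i\Lambda}\Delta\widehat f\le\int|x|^2f .
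\]
Since $\int|x|^2g_\alpha=1/(\pi\alpha^2)$, this completes (i). It also bounds $\int|x|^2|f|$, and hence the Hessian of $\widehat f$. The lower bound for $\widehat f$ in (ii) follows.

Now let $\alpha$ be large and put $q=e^{-\pi\alpha a^2}$. By the identities above and Poisson summation for $\Delta f$,
\[
\int\widehat f=f(0)\lesssim\alpha q,\qquad4\pi^2\int|\xi|^2\widehat f=-\Delta f(0)=\sum_{\lambda\ne0}\Delta f(\lambda)\le\sum_{\lambda\ne0}\Delta g_\alpha(\lambda)\lesssim\alpha^2q .
\]
Regard $f$ as a function of $t=|x|$. Then $f(t)=\int\widehat f(\xi)J_0(2\pi t|\xi|)\,d\xi$, and $|J_0''(s)|\lesssim s^{-1/2}$. For $t\ge a/2$, H\"older's inequality gives
\[
|f''(t)|\lesssim\int|\xi|^{3/2}\widehat f\lesssim\alpha^{7/4}q .
\]
On the other hand, $g_\alpha''(t)\gtrsim\alpha^2q$ on $[a/2,a+1/\alpha]$. So $h''\gtrsim\alpha^2q$ on this interval, while $h(a)=h'(a)=0$. On $[0,a/2]$ we have $h\ge q^{1/4}-f(0)\ge q^{1/4}/2$.
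\end{proof}

\subsection{The case of equality}
\begin{lemma}\label{lem:rigid}
Let $Y\subset\C$ have finite covering radius, and suppose that all distances between distinct points of $Y$ lie in $\{a\}\cup[a+\eta,\infty)$, for some $\eta>0$. Suppose also that the Fourier transform of $\delta_Y-1$ vanishes near the origin. Then $Y$ is congruent to $\Lambda$.
\end{lemma}
\begin{proof}
By Fejes T\'oth's theorem \cite{FT}, each Voronoi cell $V_y$ has area at least $1$, with equality only if $V_y$ is a rotated copy of $\hex$ centered at $y$. Call $y$ \emph{irregular} if equality fails.

We claim that $|V_y|\ge1+\eta_1$ at all irregular points, for some $\eta_1>0$. Otherwise, translates of $Y$ converge to a set in which the origin has six neighbors at distance $a$. Because of the gap in the distances, the approximating points have six neighbors at distance exactly $a$. Their cells then have area $1$, a contradiction.

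Let $\psi$ be the convolution of $(1+|x|^2)^{-2}$ with a nonzero, nonnegative Schwartz function whose spectrum lies in a small disk. Then $\psi\asymp(1+|x|^2)^{-2}$ and $|\nabla^j\psi|\lesssim\psi$. For $T\ge1$ and $\psi_T=\psi(\cdot/T)$, the hypothesis gives $\sum_y\psi_T(y)=\int\psi_T$ and $\sum_y\Delta\psi_T(y)=0$. With $\kappa=\frac14\int_\hex|x|^2$ we obtain
\[
0=\sum_{y\in Y}\Big(\int_{V_y}\psi_T-\psi_T(y)-\kappa\Delta\psi_T(y)\Big).
\]
By Taylor's formula, the term of an irregular point is at least $(\eta_1-C/T)\psi_T(y)$, and every other term is $O(T^{-3}\psi_T(y))$. Hence the sum of $\psi_T$ over the irregular points is $O(1/T)$. Letting $T\to\infty$ shows that there are none. So all Voronoi cells are regular hexagons of area one.
\end{proof}

\subsection{The local lower bound}
\begin{prop}\label{prop:low}
Let $X\in\GG_n$, let $E$ be the field of Lemma~\ref{lem:field}, and let $\Omega$ be a box of size $L$. Then
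\[
2\pi\int_\Omega|E|^2\ge\int_\Omega e(\rho)+c_1\DD(\Omega)-CL .
\]
\end{prop}
\begin{proof}
\emph{Step 1: truncation.} Let $\nu=\delta_{X\cap\Omega}$, $N=\#(X\cap\Omega)$ and $d(x)=\dist(x,\partial\Omega)$. Put
\[
E'=\min\{1,\dist(\cdot,\Omega^c)\}E,\qquad m'=b*\nu-\dv E',\qquad\sigma=\nu-m'.
\]
The function $m'$ is bounded, has integral $N$, and equals $\rho\one_\Omega$ where $d>1$. By \eqref{eq:smear}--\eqref{eq:lin} and \eqref{eq:e}, it suffices to prove
\begin{equation}\label{eq:goal}
F(\sigma)\ge\int\big(c_\Lambda-\tfrac12\log\rho\big)m'+c_1\DD(\Omega)-CL .
\end{equation}
Write $\langle\sigma\rangle_k=\iint k(x-y)\,d\sigma(x)d\sigma(y)$, with the diagonal included. By \eqref{eq:frullani},
\begin{equation}\label{eq:mix}
F(\sigma)=\frac12\int_0^\infty\big(\langle\sigma\rangle_{g_\alpha}-N+Ne^{-\pi\alpha}\big)\frac{d\alpha}\alpha .
\end{equation}
We will also use that $|\int G\,d\sigma|\lesssim L^2\|\nabla G\|_\infty$, which holds because $b*\nu-m'=\dv E'$.

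\emph{Step 2: localization.} Let $\chi_p(x)=(2/L)^{1/2}e^{-\pi|x-p|^2/L}$. Then $\int\chi_p(x)\chi_p(y)\,dp=g_{1/2L}(x-y)$, so that
\begin{equation}\label{eq:slide}
\langle\sigma\rangle_{g_{\alpha+1/2L}}=\int_\C\langle\chi_p\sigma\rangle_{g_\alpha}\,dp .
\end{equation}
Fix $\alpha$ and $p$, and write $\rho_p=\rho(p)$ and $\chi=\chi_p$. Use the minorant adapted to the density $\rho_p$, namely $f=f_{\alpha/\rho_p}(\sqrt{\rho_p}\,\cdot)$, and let $h=g_\alpha-f$. Then
\[
\langle\chi\sigma\rangle_{g_\alpha}=h(0)\int\chi^2d\nu-\int\chi\cdot\big(h*(\chi m')\big)(2\,d\nu-m'dx)+R_p,
\]
where
\[
R_p=\langle\chi\sigma\rangle_f+\sum_{\substack{y,y'\in X\cap\Omega\\y\ne y'}}\chi(y)\chi(y')h(y-y')\ge0 .
\]
By Lemma~\ref{lem:cert}(i), $h(0)=\vartheta_0(\alpha/\rho_p)$, $\int h=\vartheta_1(\alpha/\rho_p)/\rho_p$ and $\int(1+|x|^2)h\lesssim\varpi(\alpha)$. Moreover, $h$ is radial and $|\nabla^2(\chi\rho)|\lesssim L^{-3/2}$. For $x$ within distance $1$ of $\Omega$, it follows that
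\[
\Big|h*(\chi m')(x)-\chi(x)\rho(x)\int h\Big|\lesssim\frac{\varpi(\alpha)}{\sqrt L}\Big(\frac1L+\frac1{1+d(x)^2}\Big).
\]
The first term comes from Taylor's formula for $\chi\rho$, and the second from the set where $m'\ne\rho$.

Insert this estimate and integrate over $p$. We have $\int\chi_p(x)\,dp\asymp\sqrt L$, and the expression in parentheses has integral $O(L)$ against $\nu+|m'|$. So the total error is $O(\varpi(\alpha)L)$. In the main terms we use
\[
\int\chi_p(x)^2G(p)\,dp=G(x)+O(L\|\nabla^2G\|_\infty)
\]
for $G=\vartheta_0(\alpha/\rho)$ and $G=\vartheta_1(\alpha/\rho)/\rho$. Both satisfy $|\nabla^jG|\lesssim\varpi(\alpha)L^{-j}$ for $j=1,2$. Up to $O(\varpi(\alpha)L)$, the main terms therefore add up to
\[
\int(\vartheta_0-2\vartheta_1)(\alpha/\rho)\,d\nu+\int\vartheta_1(\alpha/\rho)\,m'=\int\vartheta(\alpha/\rho)\,m'+O(\varpi(\alpha)L).
\]
We conclude that
\begin{equation}\label{eq:gauss}
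\langle\sigma\rangle_{g_{\alpha+1/2L}}\ge\int\vartheta(\alpha/\rho)\,m'-C\varpi(\alpha)L+\int\widetilde R_p\,dp
\end{equation}
for any measurable $\widetilde R_p\le R_p$. No measurability of the minorants is needed, since they no longer appear in the inequality that we integrate.

\emph{Step 3: the remainder.} Let $\alpha_0=\alpha_1\sup\rho$ and $\alpha\in[\alpha_0,\alpha_0+1]$, and put $a_p=a/\sqrt{\rho_p}$. By Lemma~\ref{lem:cert}(ii) there are $\eta>0$ and a Schwartz function $\phi$, with $\widehat\phi=1$ near $0$, such that
\[
h(x)\gtrsim(|x|-a_p)^2\quad\text{for }|x|\le a_p+\eta,\qquad\langle\chi\sigma\rangle_f\gtrsim\|\phi*(\chi\sigma)\|_2^2 .
\]
Both are independent of $p$ and $\alpha$. Let $K$ be a large constant, and assume $L\ge K^4$. For a particle $y\in\Omega\cap B(p,\sqrt L)$ with $d(y)\ge K$, define
\[
R(y)=\sum\big(|y'-y''|-a_p\big)^2+\chi(y)^{-2}\int_{B(y,K)}|\phi*(\chi\sigma)|^2 .
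\]
The sum is over pairs of distinct particles in $B(y,K)$ at distance at most $a_p+\eta$. Since $\chi\asymp L^{-1/2}$ on $B(y,K)$, we have $\sum_yR(y)\le C_KLR_p$.

Fix $\delta>0$ much smaller than $\eta$. We claim that, if $K$ is large enough, then $R(y)\le1/K$ implies that $y$ has distortion less than $\delta$. If not, take counterexamples with $K\to\infty$, and center them at $y$. The weights $\chi/\chi(y)$ are uniformly bounded and tend to $1$ locally uniformly. Along a subsequence, $\rho_p\to t>0$ and the configurations converge locally to a set $Y$ with finite covering radius. All distances in $Y$ that are smaller than $a/\sqrt t+\eta$ equal $a/\sqrt t$, and $\phi*(\delta_Y-t)=0$. By Lemma~\ref{lem:rigid}, $Y$ is a triangular lattice of density $t$. So the distortion at $y$ tends to zero, a contradiction.

Fix such a $K$. When $R(y)\le1/K$, the twelve edges of the six triangles around $y$ all occur in $R(y)$. The shape of a nearly equilateral triangle depends smoothly on its side lengths. Also, $a_p$ differs from the spacing at $y$ by $O(L^{-1/2})$. Thus $\eps(y)^2\lesssim R(y)+1/L$. This is trivially true when $R(y)>1/K$ as well. We may therefore take
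\[
\widetilde R_p=\frac{c_1}L\sum_y\Big(\eps(y)^2-\frac CL\Big),
\]
with the sum over the particles considered above. Only $O(L)$ particles have $d(y)<K$, so $\int\widetilde R_p\,dp\ge c_1\DD(\Omega)-CL$. For all other values of $\alpha$ we take $\widetilde R_p=0$.

\emph{Step 4: integration over $\alpha$.} Let $J=[\alpha_0,\alpha_0+1]+1/2L$. For every $\alpha>0$,
\[
\langle\sigma\rangle_{g_\alpha}\ge\int\vartheta(\alpha/\rho)\,m'-C\varpi(\alpha)L+c_1\one_J(\alpha)\DD(\Omega).
\]
For $\alpha\ge1/L$ this follows from \eqref{eq:gauss} and $\vartheta'=O(\varpi)$. For $\alpha<1/L$ it holds because the left side is nonnegative and $\vartheta(\alpha)\lesssim\alpha^2$. Insert it in \eqref{eq:mix}, and use \eqref{eq:cL} and $\int m'=N$. This gives \eqref{eq:goal}.
\end{proof}

\section{A crystal with variable density}\label{sec:up}

\begin{prop}\label{prop:up}
Let $r$ be small enough, and let $\Omega$ be a box of size $L$. There are a $2r$-separated set $X^\circ$ and a field $E^\circ$ such that $|E^\circ|\lesssim1$ and $\dv E^\circ=b*\delta_{X^\circ}-\rho$ in $\Omega$, and
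\[
2\pi\int_\Omega|E^\circ|^2\le\int_\Omega e(\rho)+CL .
\]
\end{prop}

\begin{proof}
Translate, and enlarge $L$ by a bounded factor, so that $L=8^K$ with $K$ an integer and $\Omega\subseteq[2L/5,3L/5]^2$. Modify $\rho$ outside $[L/3,2L/3]^2$ so that it is constant outside $[L/4,3L/4]^2$ and still satisfies \eqref{eq:rho}. Let $\QQ=[-L,2L]^2$. Fix a smooth probability density $\phi$ supported in the unit disk, and let $\phi_t=t^{-2}\phi(\cdot/t)$. We identify functions with $2$-forms, so that Lemma~\ref{lem:div} also solves the equation $d\omega=k$. The density $b$ is not used before Step 4.

\emph{Step 1: the orientation.} For $0\le k\le K$, let $T_k$ be the union of the lines of the square grid with vertices $2^{-k}L\Z^2$. Define
\[
s(x)=\min_{0\le k\le K}\big(4^k+\dist(x,T_k)\big).
\]
This function is $1$-Lipschitz, and $1\le s\le2\cdot4^K=2L^{2/3}$. The set $\{s\le t\}$ lies within distance $t$ of a grid $T_k$ with $2^k\le\sqrt t$. Its area in a disk of radius $\tau$, with $t\le\tau\lesssim L$, is therefore $O(t^{3/2}\tau)$. Summing over dyadic $t$,
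\begin{equation}\label{eq:s}
\int_{B(x,\tau)}s^{-7/4}\lesssim\tau,\qquad1\le\tau\lesssim L .
\end{equation}

Let $\varphi=\frac12\log\rho$. We construct a $1$-form $\omega$ supported in $\QQ$ with
\begin{equation}\label{eq:omega}
d\omega=-\Delta\varphi,\qquad|\nabla^j\omega|\lesssim s^{-2-j}.
\end{equation}
Split $-\Delta\varphi$ with a smooth partition of unity attached to the vertices of $T_K$, whose mesh is $4^K$. This assigns to each vertex a mass $O(4^{2K}/L^2)=O(4^{-K})$. Pass from level $k+1$ to level $k$ by rounding the coordinates of the vertices down and adding the masses. The masses at level $k$ are $O(4^{-k})$. Let $\mu_k$ be the measure they form, convolved with $\phi_{4^k}$. At level $0$ all the mass is at the origin, so $\mu_0=0$ because $\int\Delta\varphi=0$.

By Lemma~\ref{lem:div}, $-\Delta\varphi-\mu_K=d\omega_K$ with $|\nabla^j\omega_K|\lesssim4^{-K(2+j)}$. For $k<K$, we turn $\mu_{k+1}$ into $\mu_k$ by shrinking each bump to radius $4^k$ and sliding it along at most two edges of $T_{k+1}$. The flux of this motion gives $\mu_{k+1}-\mu_k=d\omega_k$, where $\omega_k$ is supported within distance $O(4^k)$ of $T_{k+1}$ and $|\nabla^j\omega_k|\lesssim4^{-k(2+j)}$. On the support of $\omega_k$ we have $s\lesssim4^k$. So $\omega=\sum_k\omega_k$ satisfies \eqref{eq:omega}.

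The form $\omega+{*d\varphi}$ is closed, and hence equals $d\theta$ for a real function $\theta$. Put
\[
A=\sqrt\rho\,e^{i\theta}\,dz .
\]
As $(d\varphi+i{*d\varphi})\wedge dz=0$, we have $dA=i\omega\wedge A$. Consequently,
\[
|\nabla A|\lesssim L^{-1}+s^{-2},\qquad|\nabla^jA|\lesssim s^{-j},\qquad|\nabla^jdA|\lesssim s^{-2-j}.
\]
Outside $\QQ$ the form $A$ is constant, so $\int dA=0$.

\emph{Step 2: the dislocations.} Let $Y\subset\C$ be a maximal set such that $|y-y'|\ge\frac1{20}\min\{s(y),s(y')\}$ for distinct $y,y'\in Y$. The disks $B(y,s(y)/20)$ cover the plane, and the disks $B(y,s(y)/2)$ have bounded overlap. Take a partition of unity $\chi_y$ subordinate to the disks $B_y=B(y,s(y)/10)$, with $|\nabla^j\chi_y|\lesssim s^{-j}$. Let $\gamma_y=\int\chi_y\,dA=O(1)$.

The disks $B_y$ that meet $\QQ$ have a finite, connected intersection graph. Choose a rooted spanning tree of this graph. Let $\Sigma_y$ be the sum of the $\gamma_{y'}$ over the subtree starting at $y$, and let $\lambda_y\in\Lambda$ be nearest to $\Sigma_y$. At the root both vanish. Let $\lambda_y'\in\Lambda$ be $\lambda_y$ minus the sum of the $\lambda_{y'}$ over the children of $y$. Writing $y^-$ for the parent of $y$, we have
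\[
\sum_y\lambda_y'\delta_y-dA=\sum_y(\gamma_y\delta_y-\chi_y\,dA)+\sum_{y\ne\mathrm{root}}(\Sigma_y-\lambda_y)(\delta_{y^-}-\delta_y).
\]
Each term on the right has integral zero and bounded coefficients. It is the differential of a $1$-form supported in $B(y,s(y)/2)$, whose derivatives of order $j$ are $O(\dist(\cdot,Y)^{-1-j})$. To see this, cut off the forms $d\arg(\cdot-y)/2\pi$ and $d\arg(\cdot-y^-)/2\pi$ at scale $s(y)$, and apply Lemma~\ref{lem:div} to the smooth remainder.

Let $A'$ be the sum of these forms. Then $A+A'$ is closed on $\C\setminus Y$ and has periods in $\Lambda$. Hence
\[
A+A'=du\qquad\text{for a smooth map }u:\C\setminus Y\to\C/\Lambda .
\]
Put $w=(1+\dist(\cdot,Y))^{-1}$, so that $w\gtrsim1/s\gtrsim L^{-2/3}$. Let $J=\det Du$. At distance at least $1$ from $Y$,
\begin{equation}\label{eq:u}
|du-A|\lesssim w,\qquad|D^2u|\lesssim w^2+L^{-1},\qquad|\nabla^j(J-\rho)|\lesssim w^{1+j}.
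\end{equation}
We also have
\begin{equation}\label{eq:w}
\int_{B(x,\tau)}w^{7/4}\lesssim\tau,\qquad1\le\tau\lesssim L .
\end{equation}
Indeed, each $B_y$ contributes $O(\min\{s(y),\tau\}^{1/4})$. If $s(x)\ge4\tau$, only $O(1)$ of them meet $B(x,\tau)$. Otherwise, those that do are contained in $B(x,C\tau)$, and \eqref{eq:s} applies because $s(y)^{1/4}\lesssim\int_{B_y}s^{-7/4}$. In particular, $\#(Y\cap\QQ)\lesssim L$.

Let $R_0$ be a large constant. By \eqref{eq:u}, at distance at least $R_0$ from $Y$ we have $|J-\rho|\le\frac12\min\rho$, and the lifts of $u$ are close to similarities on disks of any fixed radius. For each $x$ with $u(x)=0$ and $\dist(x,Y)\ge3R_0$, let the \emph{cell} $C_x$ be the image of $\hex$ under the local inverse of $u$ at $x$. The cells have disjoint interiors, $\int_{C_x}J=1$, and they cover all points at distance at least $4R_0$ from $Y$. Divide the rest of the plane into sets $Z_y\subseteq B(y,4R_0)$, $y\in Y$.

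\emph{Step 3: the density.} Let $\eta$ be a cutoff with bounded derivatives, equal to $0$ within distance $R_0$ of $Y$ and to $1$ beyond distance $2R_0$. For $y\in Y\cap\QQ$, choose $t_y\in[0,1)$ so that
\[
\mu_y=\big(\rho+\eta(J-\rho)\big)\one_{Z_y}+t_y\phi(\cdot-y)
\]
has integer mass. Set $q=\eta(J-\rho)+\sum_yt_y\phi(\cdot-y)$. This function is supported in a disk of radius $O(L)$. It satisfies $q\ge-\frac12\min\rho$ and $|\nabla^jq|\lesssim w^{1+j}$.

We transport $\rho+q$ to $\rho$. With $\psi(x)=x\phi(x)$ and $\psi_t=t^{-2}\psi(\cdot/t)$, define
\[
q_t=q*\phi_t,\qquad V_t=q*\psi_t\qquad(0<t\le L),
\]
\[
q_t=(2-t/L)\,q_L,\qquad V_t=\frac1L\Big(\int_{-\infty}^{x_1}q_L\,dx_1',\ 0\Big)\qquad(L<t\le2L).
\]
Then $\partial_tq_t+\dv V_t=0$ and $\rho+q_t\asymp1$. So the flow $\Phi_t$ of $v_t=V_t/(\rho+q_t)$ carries $\rho+q$ to $\rho+q_t$, and $\Phi=\Phi_{2L}$ carries it to $\rho$.

For $1\le t\le L$, let $M_t(x)=t^{-2}\int_{B(x,Ct)}w^{7/4}$. For $t>L$, let $M_t=1/L$. By \eqref{eq:w}, $M_t\lesssim1/t$, and $M_t$ has integral $O(L)$ over any disk of radius $O(L)$. We claim that, for $1\le t\le2L$,
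\begin{equation}\label{eq:v}
|v_t|\lesssim M_t^{4/7},\qquad|\nabla v_t|\lesssim t^{-1}M_t^{4/7},\qquad|\nabla^2v_t|\lesssim t^{-5/4}M_t .
\end{equation}
For $t\le L$, H\"older's inequality gives $|\nabla^jq_t|+|\nabla^jV_t|\lesssim t^{-j}M_t^{4/7}$. The case $t=L$ shows that this also holds for $t>L$. It gives the first two bounds, and the third when $t>L$.

For $t\le L$ and $j=1,2$ we also have
\[
|\nabla^jq_t|+|\nabla^jV_t|\lesssim t^{3/4-j}M_t .
\]
If $tw(x)\le1/2$, this follows by putting one derivative on $q$ and using $w^2\lesssim t^{-1/4}w^{7/4}$ on $B(x,t)$. If not, it follows from $w\lesssim t^{3/4}w^{7/4}$ on $B(x,t)$. This controls every term of $\nabla^2v_t$ except those in which both derivatives fall on $\rho$. These are $O(L^{-2}|V_t|)=O(L^{-3/2}M_t)$, since $w\lesssim L^{1/2}w^{7/4}$. This proves \eqref{eq:v}. For $t<1$ we have $|\nabla^jv_t|\lesssim w^{1+j}$, so the bounds for $t=1$ remain valid. After enlarging the constant in $M_t$, all these bounds hold for suprema over disks of bounded radius.

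By \eqref{eq:v}, $\int\|\nabla v_t\|_\infty\,dt\lesssim1$. So the maps $\Phi_t$ are uniformly bi-Lipschitz. They move points by $O(L^{3/7})$. Gr\"onwall's inequality gives
\[
|D\Phi-\mathrm{Id}|\lesssim\int_0^{2L}|\nabla v_t|\circ\Phi_t\,dt,\qquad|D^2\Phi|\lesssim\int_0^{2L}|\nabla^2v_t|\circ\Phi_t\,dt .
\]
On a disk of radius $O(L)$ and for $t\ge1$, the bounds in \eqref{eq:v} for $\nabla v_t$ and $\nabla^2v_t$ have $L^2$ norm $O(t^{-15/14}\sqrt L)$ and $L^1$ norm $O(t^{-5/4}L)$, respectively. Both are integrable in $t$. By Minkowski's inequality,
\begin{equation}\label{eq:Phi}
\sum_{x\in\QQ}\sup_{C_x}\big(|D\Phi-\mathrm{Id}|^2+|D^2\Phi|\big)\lesssim L .
\end{equation}

\emph{Step 4: the field.} Let $\Xi_x=\Phi\circ u^{-1}:\hex\to\Phi(C_x)$. These maps are uniformly bi-Lipschitz and carry Lebesgue measure to $\rho$. Let $\epsilon_x$ be the distance from $D\Xi_x(0)$ to the similarities, and let $\kappa_x=\sup|D^2\Xi_x|$. By \eqref{eq:u}, \eqref{eq:w} and \eqref{eq:Phi},
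\begin{equation}\label{eq:cells}
\sum_{x\in\QQ}(\epsilon_x^2+\kappa_x)\lesssim L .
\end{equation}
We put a particle at each point $\Xi_x(0)$. For small $r$, the disk of radius $2r$ around it lies in $\Xi_x(\hex)$.

For such a map $\Xi$, let $N_\Xi$ be the gradient field on $\hex$ with zero normal component and divergence $b(\Xi-\Xi(0))\det D\Xi-1$. It is bounded, since $\hex$ is a convex polygon \cite{Gr}. Define a field $E_x$ by $E_x\circ\Xi=D\Xi\,N_\Xi/\det D\Xi$ on $\Xi(\hex)$, and by zero elsewhere. Its distributional divergence is $b(\cdot-\Xi(0))-\rho\one_{\Xi(\hex)}$. Its energy is
\[
\mathcal J(\Xi)=2\pi\int_\hex\frac{|D\Xi\,N_\Xi|^2}{\det D\Xi}.
\]
This functional is Lipschitz with respect to the $C^1$ norm, so $\mathcal J(\Xi_x)\le\mathcal J(D\Xi_x(0))+C\kappa_x$.

Let $t=\rho(\Xi_x(0))$. Up to a rotation on the left, which does not affect $\mathcal J$, we have $D\Xi_x(0)=t^{-1/2}e^P$ with $P$ symmetric and trace-free and $|P|\lesssim\epsilon_x$. The function $P\mapsto\mathcal J(t^{-1/2}e^P)$ is smooth. It is invariant under conjugation by the rotation through $\pi/3$, so its gradient vanishes at $P=0$. At $P=0$ the field is the periodic field of the lattice, by reflection symmetry, and its energy is $e(t)/t$. Therefore
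\begin{equation}\label{eq:cellenergy}
\mathcal J(\Xi_x)\le e(t)/t+C(\epsilon_x^2+\kappa_x).
\end{equation}

It remains to treat the $O(L)$ measures $\Phi_\#\mu_y$. Each has integer mass, bounded density and support of bounded diameter. Replace it by that number of particles nearby. The number of particles per unit disk is bounded independently of $r$, so for small $r$ the whole configuration $X^\circ$ can be kept $2r$-separated. By Lemma~\ref{lem:div}, each replacement requires a bounded field with support of bounded diameter.

Let $E^\circ$ be the sum of these fields and the fields $E_x$. It has the required divergence in $\Omega$, and it agrees with the cell fields outside a set of area $O(L)$. Each $\Xi_x(\hex)$ has $\rho$-mass one, and $e(\rho)/\rho$ varies by $O(1/L)$ on it. Summing \eqref{eq:cellenergy} over the cells that meet $\Omega$ and using \eqref{eq:cells} finishes the proof.
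\end{proof}

\section{Crystallization}\label{sec:main}

\subsection{Inserting the crystal}
Let $\Omega$ be a box and $X$ a configuration. Let $H_*$ be the infimum of $H_n$ over the $n$-point configurations that agree with $X$ outside $\Omega$, and whose particles in $\Omega$ are at distance at least $2r$ from each other and from $\partial\Omega$. The number $H_*$ depends only on $X\setminus\Omega$.

\begin{prop}\label{prop:glue}
If $r$ is small enough, $X\in\GG_n$ and $\Omega$ is a box of size $L$, then
\[
H_n(X)\ge H_*+c_1\DD(\Omega)-CL .
\]
\end{prop}
\begin{proof}
Take $E$ from Lemma~\ref{lem:field}, and $X^\circ,E^\circ$ from Proposition~\ref{prop:up}. Let $W$ be a large number of constant order such that $L/W$ is an integer. Write $\Omega=\Gamma([0,L]^2)$ and $\Omega'=\Gamma([W,L-W]^2)$. The frame $\Omega\setminus\Omega'$ is a chain of $O(L)$ pieces $P_1,P_2,\dots$, each the image of a square of side $W$.

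Let $\chi$ be $1$ on $\Omega'$ and $0$ outside $\Omega$, with $0\le\chi\le1$ and $|\nabla\chi|\lesssim1/W$. Put
\[
E_1=\chi E^\circ+(1-\chi)E,\qquad X_1=(X\setminus\Omega)\cup(X^\circ\cap\Omega'),\qquad\mu=\dv E_1+m-b*\delta_{X_1}.
\]
The density $\mu$ is bounded independently of $W$, and is supported within distance $r$ of the frame. Its integral is the integer $n-\#X_1$. Enlarge the pieces by adding to each the points of this $r$-neighborhood that are closest to it. By the divergence theorem,
\[
\mu(P_k)=\int_{P_k}\rho+O(W).
\]
For $W$ large, $\mu(P_k)$ therefore lies between $\frac12\int_{P_k}\rho$ and $2\int_{P_k}\rho$.

Let $M_k=\mu(P_1\cup\dots\cup P_k)$ and $M_0=0$. Place $\lfloor M_k\rfloor-\lfloor M_{k-1}\rfloor$ new particles in a disk of radius $\asymp W$ well inside $P_k$. Their density is bounded independently of $r$ and $W$, so they can be $2r$-separated if $r$ is small. Together with $X_1$, they form an $n$-point configuration $X'$ that is admissible in the definition of $H_*$.

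Pass the fractional part of $M_k$ from $P_k$ to $P_{k+1}$. This writes $b*\delta_{X'\setminus X_1}-\mu$ as a sum of $O(L)$ bounded functions, each with integral zero and support of bounded diameter. By Lemma~\ref{lem:div}, there is a bounded field $E'$ with $\dv E'=b*\delta_{X'}-m$ that agrees with $E^\circ\one_\Omega+E\one_{\Omega^c}$ outside a set of area $O(L)$.

Now compare $X$ and $X'$ by means of \eqref{eq:split} and \eqref{eq:smear}. The function $\zeta$ vanishes on $\Omega$. By \eqref{eq:lin}, the sums of $k_b*m$ over $X\cap\Omega$ and over $X'\cap\Omega$ both equal $\frac\gamma2\int_\Omega\rho^2+O(L)$. Hence, by \eqref{eq:thomson},
\[
H_n(X')-H_n(X)\le2\pi\int_\Omega\big(|E^\circ|^2-|E|^2\big)+CL .
\]
Propositions~\ref{prop:low} and~\ref{prop:up} bound the right side by $CL-c_1\DD(\Omega)$.
\end{proof}

\subsection{Entropy}
Theorem~\ref{thm:main} follows from a tail bound for a single box.

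\begin{theorem}\label{thm:tail}
Let $n$ be large and $c\log n\le\beta<\infty$. For every box $\Omega$ of size $L\ge1$ and every $t\ge0$,
\[
\mathbf P\big(X\in\GG_n,\ \DD(\Omega)\ge t\big)\le\exp\big(C\beta L+CL^2-c_1\beta t\big).
\]
\end{theorem}
\begin{proof}
Condition on $X\setminus\Omega$. This fixes the number $N$ of particles in $\Omega$. We may assume that some configuration in $\GG_n$ is compatible with the conditioning. Then $N\lesssim L^2$ and $H_*<\infty$. We write the conditional law with integrals over unordered configurations in $\Omega$.

Take an admissible configuration that nearly attains $H_*$. Move each of its particles in $\Omega$ independently and uniformly in a disk of radius $\beta^{-1/2}<r$. By Newton's theorem the mean of the pair interaction does not change. The mean of the potential term increases by $O(N/\beta)$. By Jensen's inequality, the conditional partition function is at least
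\begin{equation}\label{eq:Zlow}
\beta^{-N}e^{-\beta H_*-CL^2}.
\end{equation}

Next we show that, for each fixed $c_2>0$,
\begin{equation}\label{eq:vol}
\int_{X\in\GG_n}e^{-c_2\beta\DD(\Omega)}\le\beta^{-N+CL}e^{CL^2}.
\end{equation}
Divide the plane into small squares of fixed size, each containing at most one particle. There are at most $e^{CL^2}$ possibilities for the set of occupied squares meeting $\Omega$. Fix one, and number the particles in order of increasing height of their squares.

Let $x_i$ be a good particle at distance more than $C$ from $\partial\Omega$. Two consecutive neighbors of $x_i$ lie below it by at least a third of the local spacing. If the squares are small enough, they come earlier in the numbering. In a suitable order $x_j,x_k$, they satisfy
\[
|x_i-x_j-e^{i\pi/3}(x_k-x_j)|\lesssim\eps_i .
\]
Thus, for every particle at distance more than $C$ from $\partial\Omega$,
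\[
e^{-c_2\beta\eps_i^2}\le e^{-c_2\beta\delta_0^2}+\sum_{j,k<i}e^{-c_3\beta|x_i-x_j-e^{i\pi/3}(x_k-x_j)|^2}.
\]
Here $c_3>0$, and the sum is over the $O(1)$ pairs whose squares are near that of $x_i$. The right side has integral $O(1/\beta)$ over the square of $x_i$, whatever the positions of the earlier particles. For the $O(L)$ particles whose squares are near $\partial\Omega$, we bound the factor by $1$. Integrating over $x_N,x_{N-1},\dots,x_1$ in this order gives \eqref{eq:vol}.

By Proposition~\ref{prop:glue}, on the event in question
\[
e^{-\beta H_n}\le e^{-\beta H_*+C\beta L-c_1\beta t/2}\,e^{-c_1\beta\DD(\Omega)/2}.
\]
Integrate using \eqref{eq:vol}, divide by \eqref{eq:Zlow}, and note that $\log\beta\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\beta_n=\infty$, then $H_n(X)\le H_*$. So Proposition~\ref{prop:glue} gives $\DD(\Omega)\lesssim L$ for every box when $X\in\GG_n$. If $\beta_n<\infty$, apply Theorem~\ref{thm:tail} with $t=K(L+L^2/\beta_n)$. By \eqref{eq:regime}, the probability is at most $n^{-3}$ for a large constant $K$. There are $O(n)$ boxes. By the Borel--Cantelli lemma and \eqref{eq:apriori}, almost surely for large $n$, all boxes satisfy $\DD(\Omega)\lesssim L+L^2/\beta_n$.

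For $L\le\sqrt n$, the set $B(p,L)\cap S_n$ is covered by $O(1)$ boxes of size $\asymp L$. The particles in $B(p,L)\setminus S_n$ are separated and lie within distance $M$ of $\partial S_n$, so there are $O(L)$ of them. This proves \eqref{eq:main} for $L\le\sqrt n$. It also gives $\DD(\C)\lesssim\sqrt n+n/\beta_n$, which covers larger $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
By separation we may assume that $L$ is large. Suppose that $B(p,4L)\subseteq S_n$, that $n$ is large, and that $\DD(B(p,3L))\le\tau$ for a small $\tau=\tau(L)$. Adding one Delaunay triangle at a time, we see that near $B(p,2L)$ the configuration is obtained from a triangular lattice of density $\rho(p)$ by moving each point by at most $1/L$. The number of particles in $B(p,L)$ thus lies between the numbers of lattice points in the disks $B(p,L\pm1/L)$. These equal $\pi\rho(p)L^2+O(L^{2/3})$, uniformly in the center \cite{Hl}.

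By Theorem~\ref{thm:main} and Markov's inequality, the remaining $p\in S_n$ occupy an area at most $C_L(\sqrt n+n/\beta_n)$. Dividing by $n$ gives the claim.
\end{proof}

\section{Orientational order and optimality}\label{sec:or}

\subsection{An approximate Cauchy--Riemann equation}
We write $\mathcal C\mu=(\pi z)^{-1}*\mu$ for the Cauchy transform.

\begin{lemma}\label{lem:CR}
Let $X\in\GG_n$. Let $B=B(p,L)$, with $L$ large and $4B\subseteq S_n$, and put $D=\DD(4B)$. Then, on $3B$,
\[
\rho^3\,\overline\Psi=G+\mathcal C\mu+\xi,
\]
where $G$ is holomorphic, $\mu$ is a measure on $3B$ of total variation $O(D)$, and $\|\xi\|_2^2\lesssim D+1$.
\end{lemma}
\begin{proof}
Fix a Delaunay triangulation. The triangles that meet $3B$ have bounded diameter, and each particle belongs to $O(1)$ of them. Call a triangle good if it has a good vertex. There are $O(D)$ other triangles.

For a good triangle $T$, take an orientation-preserving affine map of $T$ onto an elementary triangle of $\Lambda$, and write its differential as $a_T\,dz+b_T\,d\bar z$. If $x_j$ is a good vertex of $T$, then $|b_T|\lesssim\eps_j$. Another choice of the map multiplies $a_T$ and $b_T$ by the same sixth root of unity. So the functions
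\[
\psi=a_T^6,\qquad\psi'=6a_T^5b_T
\]
are well defined on $T$. Set both equal to zero on the other triangles. On the Voronoi cell of a good particle $x_j$ we have $|\psi-\rho^3\overline\Psi|\lesssim\eps_j+n^{-1/2}$. Hence
\[
\int_{3B}|\psi-\rho^3\overline\Psi|^2+|\psi'|^2\lesssim D+1 .
\]

The exterior derivative of $\psi\,dz+\psi'\,d\bar z$ is a measure on the edges. On an edge with unit direction $\tau\in\C$, its density has modulus $|[\psi]\tau+[\psi']\bar\tau|$, where brackets denote jumps. If the edge separates two good triangles $T$ and $T'$, we can choose their affine maps to agree on it. Then $[a]\tau+[b]\bar\tau=0$, and in particular $|[a]|\le|b_T|+|b_{T'}|$. Therefore
\[
[\psi]\tau+[\psi']\bar\tau=6a_T^5\big([a]\tau+[b]\bar\tau\big)+O\big(|b_T|^2+|b_{T'}|^2\big)=O\big(|b_T|^2+|b_{T'}|^2\big).
\]
On the $O(D)$ other edges the density is bounded. It follows that $\bar\partial\psi=\partial\psi'+\mu$ in $3B$, where $\mu$ has total variation $O(D)$.

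So $G=\psi-\mathcal C\mu-\partial\mathcal C(\psi'\one_{3B})$ is holomorphic in $3B$. The Beurling transform $\partial\mathcal C$ is an isometry of $L^2$, which gives the bound on $\xi$.
\end{proof}

In the situation of the lemma,
\begin{equation}\label{eq:L1}
\|\mathcal C\mu\|_{L^1(3B)}+\|\xi\|_{L^1(3B)}\lesssim L(D+1),\qquad\|G\|_{L^1(3B)}\lesssim L^2+LD .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:orient}]
We may assume that $L$ is large. Since $L\le\beta_n$, Theorem~\ref{thm:main} gives $D\lesssim L$ in Lemma~\ref{lem:CR}. By \eqref{eq:L1} and Cauchy's estimates, $|G'|\lesssim1/L$ on $2B$. Integrating the difference of the Cauchy kernels, we get
\[
\int_B|\mathcal C\mu(x+h)-\mathcal C\mu(x)|\,dx\lesssim D\,|h|\log\frac L{|h|}.
\]
Also $\|\xi\|_{L^1(3B)}\lesssim L^{3/2}$, and $|\rho(x+h)-\rho(x)|\lesssim|h|/L$. Add these contributions and divide by $|B|$.
\end{proof}

\subsection{Optimality}
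\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) Let $X\in\GG_n$ and $q\in\partial S_n$. Start from a particle within distance $M$ of $q$. As long as the current particle is good, move to a neighbor that lies farther along the outer normal at $q$ by at least half the local spacing. Good particles lie in $S_n$, so for large $n$ this stops after $O(1)$ steps. Thus every point of $\partial S_n$ is within distance $O(1)$ of a particle with distortion at least $\delta_0$. The claim follows from \eqref{eq:apriori}.

(ii) Choose a disk $B'$ with $4B'\subseteq B$ in which $\log\Delta Q$ is not harmonic. Suppose that $\DD_n(B)=o(\sqrt n)$ along a sequence of configurations in $\GG_n$. Apply Lemma~\ref{lem:CR} to $\sqrt n\,B'$, and return to the macroscopic variable. By \eqref{eq:L1}, we obtain holomorphic functions $G_n$ on $3B'$ such that $|G_n|\to(\Delta Q/4\pi)^3$ in $L^1(3B')$. A subsequence converges locally uniformly to a holomorphic function $G$ with $|G|=(\Delta Q/4\pi)^3$. Then $\log\Delta Q$ is harmonic in $B'$, a contradiction.

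(iii) Let $\beta=\beta_n<\infty$, and let $F_1$ be the conditional density of $x_1$ given the other particles. Near $S_n$ we have $\Delta\log F_1\ge-C\beta$. As in \cite{Am18}, the sub-mean-value inequality gives
\[
F_1(x)\lesssim\beta\int_{B(x,\beta^{-1/2})}F_1,\qquad x\in S_n .
\]
For $t<\delta_0$, let $A_t\subseteq S_n$ be the set of positions of $x_1$ for which $\eps_1\le t$. Two points of $A_t$ that are closer than a small constant have the same six neighbors,  and both lie within $O(t)$ of their barycenter. For large $n$, the set $A_t$ thus meets each disk of radius $\beta^{-1/2}$ in a set of area $O(t^2)$. By Fubini's theorem, $\mathbf P(\eps_1\le t)\le C\beta t^2$. Taking $t^2=1/(2C\beta)$ gives $\mathbf E\,\eps_1^2\gtrsim1/\beta$. Summing over the particles finishes the proof.
\end{proof}

\end{document}
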